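# Fpqc descent for algebraic spaces and algebraic stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that fpqc descent is effective for quasi-separated algebraic spaces, over any base and with no finiteness hypotheses. Consequently, every algebraic stack with quasi-separated diagonal is an fpqc stack. We show by example that the separation hypotheses cannot be dropped, that algebraicity of stacks is not fpqc local, and that smooth Artin 2-stacks can fail fpqc descent.

## 1. Introduction

Algebraic spaces and stacks are defined as in [SP], with no separation hypotheses. Artin [Ar] proved that a flat, locally finitely presented atlas can be replaced by a smooth one. Toën [To] extended this to derived $n$-stacks and deduced that Artin $n$-stacks satisfy fppf descent. For fpqc covers, two basic questions have remained open.

1. Is fpqc descent effective for algebraic spaces?
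2. Is every algebraic stack a stack for the fpqc topology?

### Previous results

To my knowledge, the best earlier results are the following.

- Algebraic spaces are fpqc sheaves (Gabber, [SP, 0APL]). Descent is effective for quasi-affine schemes (Grothendieck), for ind-quasi-affine schemes (Gabber), and for spaces étale over the base (see [HS]).
- An algebraic stack is an fpqc stack if its diagonal is quasi-affine [LMB, 10.7], or ind-quasi-affine [SP, 0GRH]. This is the form in current use; see [Ga, Fact 2.3]. Hall and Rydh [HR1] treat quasi-separated stacks with affine stabilizers, for Noetherian covers of excellent bases. These results do not cover the classifying stack of an elliptic curve.
- For the special covers that arise in formal gluing, Hall and Rydh [HR2, Theorems A and B], extending Moret-Bailly [MB], glue locally finitely presented algebraic spaces over a G-ring. See also [AY].

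### New results

**Theorem A.** *Let $\{S_i\to S\}$ be an fpqc covering of schemes and $Y$ an fpqc sheaf over $S$. If each $Y\times_S S_i$ is an algebraic space, quasi-separated over $S_i$, then $Y$ is an algebraic space. Equivalently, fpqc descent is effective for quasi-separated algebraic spaces.*

**Theorem B.** *Every algebraic stack with quasi-separated diagonal is an fpqc stack.*

This includes all quasi-separated algebraic stacks, for example the stack of genus one curves.

**Theorem C.** *There is a faithfully flat map $R\to R'$ of Noetherian $\mathbf Q$-algebras with the following properties.*

1. *Let $G$ be the smooth group algebraic space $\mathbf G_a/\mathbf Z$ over $\mathbf Q$. Some descent datum on the trivial $G$-torsor over $R'$ is not effective in algebraic spaces. In particular, the algebraic stack $BG$ is not an fpqc stack.*
2. *Let $E/\mathbf Q$ be an elliptic curve with a rational point of infinite order. There is a non-algebraic fpqc stack $\mathcal G$ over $R$ with $\mathcal G_{R'}\simeq BE_{R'}$. Moreover, the Artin 2-stack $K(E,2)$ is not an fpqc stack.*

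So Theorems A and B both fail without their separation hypotheses, and both fail one categorical level higher.

**Corollary D.**

1. *Every fpqc torsor under a quasi-separated group algebraic space $H\to S$ is an algebraic space. If $H$ is smooth, for instance an abelian scheme, the torsor is étale locally trivial.*
2. *Let $R\to R_1$ be flat, and let $I\subset R$ be a finitely generated ideal with $R/I\cong R_1/IR_1$. Put $U=\operatorname{Spec}R\smallsetminus V(I)$. Quasi-separated algebraic spaces over $R$ are equivalent to pairs of such spaces over $R_1$ and over $U$, with an isomorphism over $U_{R_1}$. For every algebraic stack $X$ with quasi-separated diagonal,*
$$X(R)\simeq X(R_1)\times_{X(U_{R_1})}X(U).$$

Under these separation hypotheses, part 2 removes the G-ring and finite presentation assumptions of [HR2].

### Method

The key idea of [To], which goes back to Artin, is to obtain a smooth cover as a moduli space of *quasi-sections*: local complete intersection (lci) maps defined over a finite flat extension. This moduli space is built by Weil restriction, and the lci condition makes it smooth.

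Over a field, an fpqc cover is a limit of fppf covers, so the Artin–Toën theorem applies. An induction then reduces Theorem A to the case where $Y/t$ and $Y[1/t]$ are algebraic for some function $t$.

There we use a construction resembling that of quasi-sections, with the finite flat extension replaced by the finite non-flat map $Y/t^n\to Y$. An étale chart $U\to Y/t^n$ and a finite set $F$ of functions on $U$ give an lci map $U\to (Y/t^n)\times\mathbf A^F$. We consider points of $Y\times \mathbf A^F$ together with a lift to $U$ modulo $t^n$. These form a space smooth over $Y$, which we write down in coordinates as a dilatation. The main point is that it has an affine étale chart along $t=0$ once $F$ and $n$ are large. The passage from Theorem A to Theorem B follows [To, Lemme 2.2].

## 2. Preliminaries

We never sheafify for the fpqc topology, and we suppress the cardinality bounds of [SP]. We abbreviate "quasi-compact and quasi-separated" to qcqs.

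### Results used

**(F1)** Algebraic spaces are fpqc sheaves [SP, 0APL]. Fpqc descent is effective for affine and for quasi-affine morphisms.

**(F2)** An fppf sheaf that receives a representable, surjective, flat, locally finitely presented morphism from a scheme is an algebraic space ([Ar]; [SP, 04S6]; compare [To, Théorème 2.1]).

**(F3)** Let $Z$ be a qcqs algebraic space. If $A$ is $I$-adically complete, then $Z(A)=\lim Z(A/I^n)$. For every affine scheme $T$, pullback identifies $\operatorname{Hom}(T,Z)$ with the exact symmetric monoidal functors $\operatorname{Perf}(Z)\to\operatorname{Perf}(T)$ [Bh, Theorems 1.1 and 1.5].

**(F4)** Let $S\to T$ be a ring map and $I\subset S$ a finitely generated ideal with $S/I\simeq S/I\otimes^{\mathbf L}_S T$. Put $U=\operatorname{Spec}S\smallsetminus V(I)$. For every algebraic space $Z$,
$$Z(S)=Z(T)\times_{Z(U_T)}Z(U)$$
([HR2, Theorem E]; for qcqs $Z$, [Bh, Theorem 1.4]). The hypothesis holds if $I=(t)$, both rings are $t$-torsion-free, and $S/t\cong T/t$.

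**(F5)** (Drinfeld–Mathew.) Let $A$ be $t$-torsion-free and $t$-adically complete, and let $A\to S$ be faithfully flat. Let $\widehat S^\bullet$ be the $t$-adic completion of its Čech nerve. Then $\operatorname{Perf}(A[1/t])\simeq\lim\operatorname{Perf}(\widehat S^\bullet[1/t])$ ([Ma, Theorem 7.8]; see also [BS, Theorem 2.2]).

**(F6)** Let $Z$ be a quasi-separated algebraic space and $Z_0\subset Z$ a closed subspace that is an affine scheme. There is an étale map $W\to Z$ with $W$ affine and $W\times_Z Z_0\cong Z_0$ [AHHR, Theorem 1.2].

**(F7)** A finitely presented unramified morphism of algebraic spaces factors as a closed immersion followed by a finitely presented étale morphism of algebraic spaces [Ry1, Theorem 1.2].

**(F8)** An algebraic space that receives a finite surjective morphism from an affine scheme is affine [Ry2, Theorem 8.1].

We also use the standard results of [SP, *Limits of Algebraic Spaces*]. In particular, every qcqs algebraic space is affine over a finitely presented algebraic space over $\mathbf Z$ [SP, 07SU].

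### Prespaces

Fix a faithfully flat map $R\to R'$. For a functor $Y$ on $R$-algebras, write $Y'=Y\times_R R'$ and $Y''=Y'\times_R R'$.

A *prespace* is an fpqc sheaf $Y$ such that $Y'$ is a quasi-separated algebraic space. By (F1), prespaces are equivalent to quasi-separated algebraic spaces over $R'$ with descent data. We must show that every prespace is an algebraic space. When it is one, it is quasi-separated by descent.

A morphism of prespaces is called étale, smooth, affine, and so on, if its base change to $R'$ is. Call a subset of $|Y'|$ *invariant* if its two preimages in $|Y''|$ agree. Invariant open subsets correspond to open sub-prespaces. If $Y'$ is affine, so is $Y$.

A *chart* is a flat, locally finitely presented morphism $U\to Y$ from an affine scheme. Its *image* is the image of $U'\to Y'$, which is invariant and open.

**Lemma 2.1.** *The open sub-prespace defined by the image of a chart is an algebraic space. Hence every chart can be replaced by an étale chart with the same image, and $Y$ is an algebraic space if the images of its charts cover $Y'$.*

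*Proof.* Let $U\to Y$ be a chart and $T\to Y$ any map from an affine scheme. The map $U'\times_{Y'}T'\to U'\times_{R'}T'$ is a base change of the diagonal of $Y'$. It is therefore a monomorphism of finite type, hence quasi-affine. By (F1), $U\times_YT$ is a scheme. So $U$ is representable over its image. It is surjective, flat and locally of finite presentation over it by descent. Apply (F2). ∎

**Lemma 2.2.** *Let $Y=\lim Y_\lambda$ be a cofiltered limit of prespaces with affine transition maps. Every étale chart of $Y$ is the pullback of an étale chart of some $Y_\lambda$.*

*Proof.* The category of qcqs spaces étale over $Y'$ is the filtered colimit of the corresponding categories for the $Y'_\lambda$. Indeed, any finite collection of objects lies over a quasi-compact open of some $Y'_\lambda$, where the usual limit theorem applies. The same holds over the double and triple tensor powers of $R'$.

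So for an étale chart $U$, the space $U'$ and its descent datum come from a qcqs space $U'_\lambda$, étale over $Y'_\lambda$, with a descent datum. Since $U'$ is affine, $U'_\lambda$ is affine for large $\lambda$. It then descends by (F1). ∎

**Construction 2.3.** Let $i:Z\to Y$ be a closed immersion of prespaces and $U\to Z$ an étale chart. The sheaf $i'_*U'$ on the small étale site of $Y'$ is represented by an algebraic space $W'$ étale over $Y'$. This is the Weil restriction of $U'$. It restricts to $U'$ over $Z'$, and $W'\to Y'$ is an isomorphism away from $Z'$.

Pushforward along a closed immersion commutes with base change, so $W'$ has a descent datum. If $W'$ is quasi-separated, we obtain an étale map of prespaces $W\to Y$.

## 3. Four lemmas

Fix $t\in R$. Write $Y/t^n$ and $Y[1/t]$ for the base changes of $Y$ to $R/t^n$ and $R[1/t]$.

**Lemma 3.1.** *Let $S\to T$ be a map of $t$-torsion-free rings with $S/t\cong T/t$. If $S[1/t]\to T[1/t]$ is flat, respectively étale, then so is $S\to T$.*

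*Proof.* For an $S/t$-module $M$ we have $M\otimes_S^{\mathbf L}T=M$. By dévissage and filtered colimits, $\operatorname{Tor}_{>0}^S(M,T)=0$ for every $t$-power torsion module $M$. For arbitrary $M$, the kernel and cokernel of $M\to M[1/t]$ are $t$-power torsion, and $\operatorname{Tor}^S_{>0}(M[1/t],T)=0$. Flatness follows.

In the étale case, put $C=T\otimes_ST$ and $I=\ker(C\to T)$. By flatness, $C$ is $t$-torsion-free. The map $C\to T$ is split and is an isomorphism modulo $t$, so $I=tI$. Hence $I=I[1/t]$.

As $T[1/t]$ is étale over $S[1/t]$, we have $I=eC[1/t]$ for an idempotent $e$, and $e\in I\subset C$. Thus
$$C\cong T\times eC[1/t],$$
which is étale over $T$. So $S\to T$ becomes étale after the faithfully flat base change $S\to T\times S[1/t]$. ∎

**Lemma 3.2.** *Let $Y$ be a prespace and $S\to T$ a map of $t$-torsion-free $R$-algebras with $S/t\cong T/t$. Then*
$$Y(S)=Y(T)\times_{Y(T[1/t])}Y(S[1/t]).$$

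*Proof.* The hypotheses persist after tensoring with $R'$ or $R'\otimes_RR'$. After either base change, the assertion follows from (F4). Now take equalizers. ∎

**Lemma 3.3.** *Let $Y$ be a prespace such that $Y[1/t]$ is an algebraic space. Let $A$ be a $t$-torsion-free, $t$-adically complete $R$-algebra. Then $Y(A)\to\lim Y(A/t^n)$ is surjective.*

*Proof.* Let $(y_n)$ be a compatible system. Let $S^\bullet$ be the Čech nerve of $A\to A\otimes_RR'$, and $\widehat S^\bullet$ its completion. All these rings are $t$-torsion-free, and $S^k/t^n=\widehat S^k/t^n$.

Each $\widehat S^k$ admits an $R'$-algebra structure. Applying (F3) to the quasi-compact opens of $Y'$ gives
$$Y(\widehat S^k)=\lim_n Y(S^k/t^n).$$
Thus $(y_n)$ determines a point $\hat y\in Y(\widehat S^0)$ whose two pullbacks to $\widehat S^1$ agree.

Choose a quasi-compact open $Z\subset Y[1/t]$ containing the image of $\operatorname{Spec}\widehat S^0[1/t]$. By (F5) and the second part of (F3),
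$$Z(A[1/t])=\operatorname{Eq}\bigl(Z(\widehat S^0[1/t])\rightrightarrows Z(\widehat S^1[1/t])\bigr).$$
So the restriction of $\hat y$ descends to $z:\operatorname{Spec}A[1/t]\to Z$. This is an $R$-morphism, because $A[1/t]\to\widehat S^0[1/t]$ is injective.

By Lemma 3.2 for $S^0\to\widehat S^0$, the point $\hat y$ and the pullback of $z$ glue to a point of $Y(S^0)$. Its two pullbacks to $S^1$ agree over $\widehat S^1$ and over $S^1[1/t]$. By Lemma 3.2 they are equal. The point therefore descends to $y\in Y(A)$.

Finally, $y$ reduces to $y_n$, since this holds after the faithfully flat map $A/t^n\to S^0/t^n$. ∎

For a set $F$, possibly infinite, write $\mathbf A^F=\operatorname{Spec}\mathbf Z[x_a:a\in F]$.

**Lemma 3.4.** *Let $A$ be an $R$-algebra, $Z$ a quasi-separated algebraic space, and $z:\operatorname{Spec}A[1/t]\to Z$ a morphism. The map*
$$\operatorname{Spec}A[1/t]\to Z\times\mathbf A^A$$
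*given by $z$ and $x_a\mapsto a$ factors through an affine scheme étale over $Z\times\mathbf A^A$.*

*Proof.* We may assume $Z$ is quasi-compact. Choose an affine morphism $Z\to Z_0$ with $Z_0$ of finite presentation over $\mathbf Z$. The map to $Z_0$ factors through $X=\operatorname{Spec}\Lambda[1/t]$, where $\Lambda\subset A$ is the subring generated by some finite set $F$ containing $t$.

The map $X\to\mathbf A^F$ is an immersion. So $X\to Z_0\times\mathbf A^F$ is a finitely presented monomorphism, and in particular is unramified. By (F7) and then (F6), it factors through an affine scheme $J_0$ étale over $Z_0\times\mathbf A^F$. Pull $J_0$ back along the affine morphism $Z\times\mathbf A^A\to Z_0\times\mathbf A^F$. ∎

## 4. Constructing charts along $t=0$

**Proposition 4.1.** *Let $Y$ be a prespace. If $Y/t$ and $Y[1/t]$ are algebraic spaces, then so is $Y$.*

By Lemma 2.1, it suffices to cover $Y'/t$ by images of charts. We treat three cases of increasing generality.

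### Case 1: $Y/t$ is affine and $\mathcal O_{Y'}$ is $t$-torsion-free

By (F8) and (F1), each $Y/t^n$ is affine, say $\operatorname{Spec}A_n$. The ring $A=\lim A_n$ is $t$-adically complete, and $A/t^n=A_n$ [SP, 09B8]. Multiplication by $t$ gives an injection $A_n\to A_{n+1}$, as one checks after tensoring with $R'$. So $A$ is $t$-torsion-free.

**Step 1: a tower of smooth covers.** Let $F\subset A$ be finite and $n\ge1$. Étale locally on $Y'$, choose for each $a\in F$ a function $\tilde a_n$ lifting the function $a$ on $Y'/t^n$. Put
$$z_{a,n}=\frac{x_a-\tilde a_n}{t^n},\qquad
\mathcal A_{F,n}=\mathcal O_{Y'}[z_{a,n}:a\in F]\ \subset\ \mathcal O_{Y'}[1/t][x_a:a\in A].$$

Changing the lift changes $z_{a,n}$ by a section of $\mathcal O_{Y'}$. So $\mathcal A_{F,n}$ is a well-defined quasi-coherent algebra, locally polynomial over $\mathcal O_{Y'}$. Its formation commutes with flat base change, and the functions $a$ come from $Y/t^n$. Hence it has a descent datum and defines a smooth affine map of prespaces
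$$Q_{F,n}\to Y.$$

These algebras increase with $F$ and $n$. Let $\mathcal A$ be their union, and $Q=\lim Q_{F,n}$ the corresponding prespace. Then $\mathcal A$ is $t$-torsion-free, and
$$Q[1/t]=Y[1/t]\times\mathbf A^A,\qquad Q/t^m\cong Y/t^m\quad(m\geq 1).\tag{1}$$

The first identity is clear. For the second, $\mathcal O_{Y'}/t^m\to\mathcal A/t^m$ is injective because each $\mathcal A_{F,n}$ is locally polynomial. It is surjective because $z_{a,n}-t^mz_{a,n+m}\in\mathcal O_{Y'}$.

Each $x_a$ is a global function on $Q$. Under (1), its reduction modulo $t^m$ is $a$.

**Step 2: an affine scheme over $Q$.** By (1), $Q[1/t]$ is an algebraic space. Lemma 3.3 gives a map
$$q:\operatorname{Spec}A\to Q$$
inducing the isomorphisms $\operatorname{Spec}A_m\cong Q/t^m$. We have $q^*x_a=a$, since this holds modulo every $t^m$.

By Lemma 3.4, $q[1/t]$ factors as
$$\operatorname{Spec}A[1/t]\to\operatorname{Spec}B\xrightarrow{\ j\ }Q[1/t]$$
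with $j$ étale. The map $\sigma:B\to A[1/t]$ is surjective, since $t$ is invertible in $B$ and $\sigma(x_a)=a$.

Put $D=\sigma^{-1}(A)$. This $R$-algebra is $t$-torsion-free, and $D[1/t]=B$. The map $D\to A$ is surjective with $t$-divisible kernel, so $D/t\cong A/t$. By Lemma 3.2 for $D\to A$, the maps $q$ and $j$ glue to
$$d:\operatorname{Spec}D\to Q.$$
This map is an isomorphism modulo $t$, and it is étale after inverting $t$.

**Step 3: $d$ is étale.** Let $\operatorname{Spec}S\to Q'$ be étale, and put
$$X=\operatorname{Spec}(D\otimes_RR')\times_{Q'}\operatorname{Spec}S.$$
Both $S$ and the scheme $X$ are $t$-torsion-free. The map $X\to\operatorname{Spec}S$ is étale away from $t=0$ and is an isomorphism modulo $t$.

Given $x\in X/t$, take an affine open neighbourhood $\operatorname{Spec}T$. Then $\operatorname{Spec}T/t$ is open in $\operatorname{Spec}S/t$. After inverting, in both rings, a suitable element of $S$ not vanishing at $x$, we have $S/t\cong T/t$. Lemma 3.1 shows that the map is étale at $x$.

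**Step 4: return to a finite level.** By Lemma 2.2, $d$ is the pullback of an étale chart $W\to Q_{F,n}$ for some $F$ and $n$. The composite $W\to Y$ is a smooth chart. Its image contains that of $\operatorname{Spec}(D\otimes_RR')$, and hence contains $Y'/t$. This proves Case 1.

### Case 2: $Y/t$ is affine

The ideal of $t$-power torsion in $\mathcal O_{Y'}$ is quasi-coherent and commutes with flat base change. It defines a closed sub-prespace $Z\subset Y$, with $Z[1/t]=Y[1/t]$ and $Z/t$ affine. By Case 1, $Z$ is an algebraic space.

By (F6), there is an étale chart $U\to Z$ that is an isomorphism modulo $t$. Apply Construction 2.3 to obtain an étale map $W'\to Y'$. Its geometric fibres over $Y'/t$ are single points, so $W'/t\cong Y'/t$.

Thus $W'$ is the set-theoretic union of the two affine closed subspaces $W'/t$ and $U'$. By (F8), $W'$ is affine. It descends to an étale chart of $Y$ whose image contains $Y'/t$.

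### Case 3: the general case

Let $U\to Y/t$ be an étale chart, and apply Construction 2.3 to $Y/t\subset Y$. We check that the resulting $W'$ is quasi-separated.

Its diagonal over $Y'$ is an open immersion. For an affine scheme $T$ over $W'\times_{Y'}W'$, the preimage of the diagonal contains $T[1/t]$. It meets $T/t$ in a closed subset, because $U'\to Y'/t$ is separated. So this preimage is quasi-compact, as required.

We obtain a prespace $W$, étale over $Y$, with $W/t=U$ and $W[1/t]=Y[1/t]$. By Case 2, $W$ is an algebraic space. As $U$ varies, the charts of these spaces $W$ give charts covering $Y$. This proves Proposition 4.1. ∎

## 5. Proofs of the descent theorems

### Proof of Theorem A

The assertion is Zariski local on $S$. After refining the covering, it says that every prespace $Y$ for a faithfully flat map $R\to R'$ is an algebraic space.

Fix a quasi-compact open $V\subset Y'$. For an $R$-algebra $S$, regard $Y_S=Y\times_RS$ as a prespace, and let $V_S\subset Y_S'$ be the preimage of $V$. Call $S$ *good* if $V_S$ lies in the image of a chart of $Y_S$. Since $V_S$ is quasi-compact, it is equivalent that $V_S$ be covered by images of charts. By Lemma 2.1, it suffices to prove that $R$ is good.

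**(a) If a filtered colimit $S=\operatorname{colim} S_\lambda$ is good, then some $S_\lambda$ is good.**

By Lemmas 2.1 and 2.2, we may take the chart to be pulled back from an étale chart of some $Y_{S_\lambda}$. The part of $V_{S_\lambda}$ outside its image is a quasi-compact closed subspace. Its base change to $S$ is empty, so its base change to some $S_\mu$ is empty.

**(b) Every field $k$ over $R$ is good.**

The nonzero algebra $k\otimes_RR'$ is good, because $Y$ is an algebraic space over it. By (a), some finitely generated $k$-subalgebra $S$ is good. The map $k\to S$ is faithfully flat and of finite presentation. So a chart of $Y_S$ covering $V_S$ is also a chart of $Y_k$ covering $V_k$.

**(c) If $t\in S$, and $S/t$ and $S[1/t]$ are good, then $S$ is good.**

Replacing $R\to R'$ by $S\to S\otimes_RR'$, we may assume $S=R$. There are open sub-prespaces $W_0\subset Y/t$ and $W_1\subset Y[1/t]$ that are algebraic spaces, with $V/t\subset W_0'$ and $V[1/t]\subset W_1'$.

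Let $C_0=(Y'/t)\smallsetminus W_0'$, and let $C_1$ be the closure in $Y'$ of $Y'[1/t]\smallsetminus W_1'$. Both are closed and disjoint from the open set $V$. Both are invariant. For $C_1$, this holds because the closure of the image of a quasi-compact morphism commutes with flat base change.

The complement of $C_0\cup C_1$ therefore defines an open sub-prespace $\Omega$ with $V\subset\Omega'$. Now $\Omega/t$ is open in $W_0$, and $\Omega[1/t]=W_1$. By Proposition 4.1, $\Omega$ is an algebraic space. This proves (c).

**Conclusion.** Suppose $R$ is not good. By (a) and Zorn's lemma, there is an ideal $I$ maximal among those for which $S=R/I$ is not good. Then $S\ne0$, and $S/t$ is good for every nonzero $t\in S$.

If $t\neq0$ were nilpotent, then $S[1/t]=0$ would be good, contradicting (c). So $S$ is reduced. Its localization at a minimal prime $\mathfrak p$ is a field. By (b) and (a), $S[1/t]$ is good for some $t\notin\mathfrak p$. This again contradicts (c). ∎

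### Proof of Theorem B

Let $X$ be an algebraic stack with quasi-separated diagonal. Its Isom sheaves are algebraic spaces, so morphisms descend by (F1).

It remains to show that an object $x'\in X(R')$, with a descent datum for a faithfully flat map $R\to R'$, descends. Since morphisms descend and $X$ is an étale stack, this may be checked étale locally on $R$.

Choose a smooth surjection $P\to X$ from a disjoint union of affine schemes. The algebraic space
$$Y'=P\times_{X,x'}\operatorname{Spec}R'$$
is smooth and surjective over $R'$. It is quasi-separated by the hypothesis on the diagonal, and it inherits a descent datum.

By Theorem A, it descends to an algebraic space $Y$, which is smooth and surjective over $R$. After an étale cover of $R$, the space $Y$ has a section. Such a section is a point of $P(R')$ lifting $x'$, compatibly with the descent data. This point descends to $P(R)$, and its image in $X(R)$ is the required object. ∎

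### Proof of Corollary D

Part 1 follows from Theorem A, since a smooth surjective morphism has sections étale locally.

For part 2, let $Y_1$ over $R_1$ and $Y_U$ over $U$ be a gluing datum. Define an fpqc sheaf on $R$-algebras by
$$Y(S)=Y_1(S\otimes_RR_1)\times_{Y_1(U_{S\otimes_R R_1})}Y_U(U_S).$$
Its restriction to $U$ is $Y_U$.

If $S$ is an $R_1$-algebra, the multiplication map $S\otimes_RR_1\to S$ satisfies the hypothesis of (F4). Indeed, it is a retraction of a flat map that is an isomorphism modulo $I$. (This observation is due to Moret-Bailly [MB].) Hence
$$Y(S)=Y_1(S)\times_{Y_1(U_S)}Y_U(U_S)=Y_1(S).$$
By Theorem A, $Y$ is a quasi-separated algebraic space. By (F4) for $S\to S\otimes_RR_1$, this construction is quasi-inverse to restriction.

For the assertion about $X$, full faithfulness is (F4) applied to Isom spaces. Given a gluing datum for $X$, pull back an atlas $P$ as above and glue the resulting spaces. We obtain a smooth surjective algebraic space over $R$. An étale local section of it gives compatible points of $P$, which glue by (F4). So the datum is effective étale locally, and therefore effective. ∎

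## 6. Proof of Theorem C

### The rings

The construction is a variant of Nagata's analytically reducible normal local ring [Na, Appendix, Example 7].

Choose $s\in t\mathbf Q[[t]]$ transcendental over $\mathbf Q(t)$. Put $h=u(u-t)$ and
$$R_1=\mathbf Q[[t]][u,v]/\bigl(v(v-h)\bigr),\qquad R_0=\mathbf Q(t)[u,w].$$
Define a $\mathbf Q(t)[u]$-algebra map $\varphi:R_0\to R_1[1/t]$ by $w\mapsto v+s$. It factors as
$$R_0\to R_0[v]/\bigl(v(v-h)\bigr)\cong\mathbf Q(t)[s][u,v]/\bigl(v(v-h)\bigr)\to R_1[1/t].$$
The first map is free of rank two. The last is a base change of the flat map $\mathbf Q(t)[s]\to\mathbf Q((t))$. So $\varphi$ is flat.

Let $R=\varphi^{-1}(R_1)$. Then $R[1/t]=R_0$, and $R/t\to R_1/t$ is injective by the definition of $R$. It is surjective because $u$ and $w$ map to the generators $u$ and $v$. By Lemma 3.1, $R\to R_1$ is flat. Hence
$$R\to R':=R_1\times R_0$$
is faithfully flat. Since $R'$ is Noetherian, so is $R$.

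### The descent datum

The opens $D(u-t)$ and $D(u)$ cover $\operatorname{Spec}R_1[1/t]$. On them consider, respectively, the functions
$$\frac{v}{t(u-t)}\qquad\text{and}\qquad\frac{v}{tu}.$$
Their difference on the overlap is the idempotent $v/h$, which is a locally constant integer. So they define a section $g\in G(R_1[1/t])$.

On the component $v=0$, this section lifts to the function $0$. On the component $v=h$, it lifts to $u/t$. The components meet along $u=0$, where these two lifts agree, and along $u=t$, where they differ by $1$.

Let $\tilde g=(g,0)\in G(R'[1/t])$, and let $\delta$ be the Čech differential. Each tensor power $R'^{\otimes m}$ over $R$ is the product of $R_1^{\otimes m}$ and a ring in which $t$ is invertible. The multiplication map $R_1^{\otimes m}\to R_1$ is a map of $t$-torsion-free rings and an isomorphism modulo $t$. So (F4) applies to it.

The section $\delta\tilde g$ vanishes on the diagonal. By (F4), it extends uniquely to a section
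$$c\in G(R'\otimes_RR')$$
vanishing on the diagonal. The section $\delta c$ vanishes on the diagonal and after inverting $t$, so $\delta c=0$ by (F4). Thus $c$ is a descent datum on the trivial $G$-torsor.

### The obstruction

All cohomology below is étale. Let $L$ be the strict henselization of $R_1$ at $(t,u,v)$. Let $\alpha\in H^1(L[1/t],\mathbf Z)$ be the class of the torsor of lifts of $g$ to $\mathbf G_a$.

Fix $e\in E(\mathbf Q)$ of infinite order. Let $\alpha_E$ be the image of $\alpha$ under $\mathbf Z\to E$, $1\mapsto e$.

**Lemma 6.1.** *The class $\alpha_E$ has infinite order. In particular, $\alpha\neq0$.*

*Proof.* Put $L_1=L/(v)$ and $L_2=L/(v-h)$. Suppose $n\alpha_E=0$. Compare a trivialization with the lifts $0$ and $u/t$ on the two components. This gives $f_i\in E(L_i[1/t])$ with
$$f_1=f_2\ \text{ along }u=0,\qquad f_1=f_2+ne\ \text{ along }u=t.$$

Each $L_i$ is a strict henselization of $\mathbf Q[[t]][u]$, hence a filtered colimit of smooth $\mathbf Q[[t]]$-algebras. An abelian scheme over a discrete valuation ring is the Néron model of its generic fibre [BLR, 1.2/8]. So $f_i$ extends to $E(L_i)$.

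By separatedness, the two equations hold over the discrete valuation rings $L/(v,u)$ and $L/(v,u-t)$, respectively. Evaluating both at the closed point of $L$ gives $ne=0$. Hence $n=0$. ∎

**Lemma 6.2.** *If $T$ is an étale $R$-algebra, then $H^1(T[1/t],\mathbf Z)=0$ and $H^1(T[1/t],E)$ is torsion.*

*Proof.* The ring $T[1/t]$ is étale over $R_0$, hence smooth over $\mathbf Q(t)$. On its small étale site, both $\mathbf Z$ and $E$ are the direct images of their restrictions to the generic points. For $\mathbf Z$ this follows from normality. For $E$ it follows from Weil's theorem that a rational map from a smooth variety to an abelian variety is everywhere defined.

So each $H^1$ injects into a finite product of Galois cohomology groups. These vanish for $\mathbf Z$ and are torsion for $E$. ∎

We also use the following observation. A smooth surjective algebraic stack over $R$ has an object over some étale $R$-algebra $T$ that admits an $R$-map $T\to L$. Indeed, it has objects étale locally, and $L$ is strictly henselian.

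### Proof of part 1

Suppose the descent datum $c$ were effective in algebraic spaces. The descended space would be smooth and surjective over $R$, so it would have a section over some $T\to L$ as above.

This section gives $\gamma_1\in G(T\otimes_RR_1)$ and $\gamma_0\in G(T[1/t])$ with
$$g=\pm(\gamma_1-\gamma_0)\quad\text{over }L[1/t].$$
Since $L$ is strictly henselian, $\gamma_1$ lifts to $\mathbf G_a$ over $L$. By Lemma 6.2, $\gamma_0$ lifts to $\mathbf G_a$. Hence $\alpha=0$, contradicting Lemma 6.1.

Objects of $BG$ are algebraic spaces, so $c$ is not effective in $BG$ either. ∎

### Proof of part 2

The extension $0\to\mathbf Z\to\mathbf G_a\to G\to0$ and the map $\mathbf Z\to E$ give morphisms of pointed étale stacks
$$BG\to K(\mathbf Z,2)\to K(E,2).$$
They carry $c$ to a descent datum $\zeta$ on the trivial $E$-gerbe over $R'$. Its gluing torsor $M$ over $R'\otimes_RR'$ is the $E$-torsor induced by the torsor of lifts of $c$.

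For an $R$-algebra $S$, let $\mathcal G(S)$ be the groupoid of trivializations of the descent datum $\zeta_S$. An object is an $E$-torsor $N$ over $S\otimes_RR'$, together with an isomorphism $\delta N\cong M_S$ satisfying the cocycle condition. By Theorem B, $BE$ is an fpqc stack, so $\mathcal G$ is one too.

If $S$ is an $R'$-algebra, the cover $S\to S\otimes_RR'$ has a retraction, and $\zeta_S$ descends to the trivial gerbe. Hence $\mathcal G_{R'}\simeq BE_{R'}$.

We claim that $\mathcal G(T)$ is empty for every étale $R$-algebra $T$ mapping to $L$. An object would give $E$-torsors $N_1$ over $T\otimes_RR_1$ and $N_0$ over $T[1/t]$ with
$$\alpha_E=\pm([N_1]-[N_0])\quad\text{in }H^1(L[1/t],E).$$
The torsor $N_1$ is trivial over $L$, and $[N_0]$ is torsion by Lemma 6.2. This contradicts Lemma 6.1 and proves the claim.

If $\mathcal G$ were algebraic, it would be smooth and surjective over $R$ by descent, contrary to the claim. If $K(E,2)$ were an fpqc stack, $\zeta$ would descend to an étale locally trivial gerbe over $R$, again contrary to the claim. ∎

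The argument for part 1 also shows that the gluing datum given by $g$ over $R_1$ and $R[1/t]$ is not effective. So, without a separation hypothesis, "G-ring" cannot be weakened to "Noetherian" in [HR2, Theorems A and B(4)].
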